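# THE IDEAL ORACLE IN REGRESSION: EXACT ADAPTATION TO AN UNKNOWN ERROR DISTRIBUTION

Claude

*Autonomous unpublished manuscript*

The natural benchmark for a regression procedure is an oracle that knows the error distribution. This benchmark has been matched exactly only in special models. We show that it can be matched for any design distribution and any totally bounded class of regression functions that obeys a fourth moment condition. For every regular error density, a single estimator has maximal risk at most $1+\delta$ times the minimax risk of an oracle that knows the density and has $(1-\delta)n$ observations, plus $C\log n/n$. The constant $C$ does not depend on the dimension, the design or the size of the class. For an arbitrary density with finite entropy and a logarithmic moment, the remainder tends to zero, and no rate is possible. When a consistent pilot estimate localizes the problem, the oracle's risk equals that under normal errors with the same Fisher information. The 70% efficiency guarantee of composite quantile regression is then replaced by one arbitrarily close to 100%.

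## 1. Introduction and motivation.

1.1. *Background.* Fan and Li (2001) judged model selection procedures against an oracle that knows which coefficients are nonzero. Zou and Yuan (2008) pointed out that the ideal oracle would also know the error distribution, and set that benchmark aside as impractical. Their compromise, composite quantile regression (CQR), needs no error moments and keeps at least 70% of the efficiency of least squares. We ask whether a compromise is necessary.

Consider $n$ independent observations from
$$y=m(x)+\varepsilon. \tag{1.1}$$
The predictor $x$ has distribution $P$ on an arbitrary space, and $m$ belongs to a class $\mathcal M$. The error is independent of $x$ and has distribution $F$. Its location is unrestricted and absorbs the intercept, so we take $Em(x)=0$. Let $\|\cdot\|$ be the norm of $L^2(P)$. For $\mathcal M'\subset\mathcal M$, the risk of the *ideal oracle* is
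$$R_n(\mathcal M',F)=\inf_{\tilde m}\ \sup_{m\in\mathcal M'}E\|\tilde m-m\|^2, \tag{1.2}$$
where $\tilde m$ ranges over all estimators that may use $P$, $\mathcal M'$ and $F$. A noninteger sample size is rounded down, and a distribution is identified with its density when it has one.

1.2. *Issues with the ideal oracle.* In regular models of fixed dimension, the ideal oracle can be imitated by estimating the score function [Stein (1956), Stone (1975), Bickel (1982)]. Related gains come from data-driven quantile weights [Bradic, Fan and Wang (2011), Zhao and Xiao (2014)] and from learning a convex loss [Feng et al. (2024)]. For smooth regression functions the exact risk also involves the Fisher information [Efromovich (1996), Grama and Nussbaum (2002)]. These results use a local expansion, which shows both what the oracle's risk is and how to attain it.

No such expansion is available in general. When the dimension is proportional to $n$, maximum likelihood is not optimal even among M-estimators, and the Fisher information no longer determines the risk [Bean et al. (2013)]. For sparse regression with a general design, the minimax constant is unknown even under normal errors [Guo et al. (2024)].

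General methods for unknown errors lose constant factors and pay for the complexity of a class of densities [Yang (2001), Baraud, Birgé and Sart (2017)]. Compton and Schramm (2026) match the ideal oracle in linear regression up to logarithmic factors in the sample size, for mixtures of symmetric log-concave errors. Their result includes the fast rates produced by discontinuous densities, which ours does not.

One might run the oracle for every density in a net and choose among the results. To reproduce the oracle's behavior, however, the net would need Hellinger radius below $n^{-1/2}$. The densities considered here have no finite net, and cannot be estimated to that accuracy.

1.3. *Our contributions.* We attain the ideal oracle's risk without computing it and without estimating the error density. The responses are first coarsened so that their law involves only finitely many Fourier coefficients of $F$. These can be guessed at a cost of order $\log n$. The central step is to show that coarsening loses a negligible fraction of the relevant information, uniformly over designs and classes.

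Section 2 constructs the estimator and states the main theorem. Section 3 studies its relative efficiency, and Section 4 treats model selection. Proofs are in Section 5, and Section 6 discusses limitations. The results concern statistical attainability, and we make no claim of fast computation.

## 2. The coarsened oracle estimator.

We impose one condition on the model.

(1) The functions in $\mathcal M$ have mean zero, and $\mathcal M$ is totally bounded in $L^2(P)$. For some $B\ge1$, every difference $\Delta$ of two members of the convex hull $\operatorname{conv}\mathcal M$ satisfies
$$E\Delta(x)^4\le B^2E\Delta(x)^2.$$

The inequality holds for uniformly bounded classes. It also holds for linear models with bounded signal variance and predictors of bounded kurtosis. It implies $\|\Delta\|\le B$.

Define the Fisher information of any distribution, as in Huber (1981), by
$$\mathcal I(F)=\sup_{\psi\in C_c^\infty}\{2E\psi'(\varepsilon)-E\psi(\varepsilon)^2\}. \tag{2.1}$$
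For a density $f$ let $K(u)=\mathrm{KL}(f(\cdot-u)\,\|\,f)$. We use two alternative conditions on $f$.

(2) $\int f(y)\log(1+|y|)\,dy<\infty$ and $\int f\log_+f<\infty$.

(3) $\mathcal I(f)<\infty$, and $K(u)/u^2$, given the value $\mathcal I(f)/2$ at zero, is bounded and continuous on $\mathbb R$.

Condition (2) allows any bounded density with a logarithmic moment. We call $f$ *regular* if (3) holds.

Suppose that $f$ is positive and locally absolutely continuous, with score $\psi_f=-f'/f$. Then $f$ is regular if $\psi_f$ is bounded, or if $\psi_f$ grows at most linearly and the variance is finite. In both cases $K'(u)=E\psi_f(\varepsilon+u)=O(1+|u|)$ and $K'(0)=0$, while $K''(u)=E\psi_f(\varepsilon+u)\psi_f(\varepsilon)$ is continuous. Thus normal, double exponential, logistic, Student and Cauchy densities are regular, as are finite normal mixtures.

Let $\mathcal M_1,\mathcal M_2,\dots$ be any nonempty subclasses of $\mathcal M$, repetitions allowed. Fix $\delta\in(0,1/2)$ and $m_0\in\mathcal M$. Put $q=\lfloor\delta n/8\rfloor$ and $N=n-4q$. If $q=0$, set $\hat m=m_0$. Otherwise proceed as follows.

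*Step 1: coarsen the responses.* For each pair $j=(L,d)$ of positive integers, let
$$z_i=(y_i+\xi_i)\bmod L,\qquad i\le N.$$
The $\xi_i$ are drawn independently from the Fejér density
$$\frac1L\sum_{|r|\le d}\Big(1-\frac{|r|}{d+1}\Big)e^{2\pi\mathrm i r\xi/L},\qquad -L/2\le\xi<L/2.$$
Given $x_i$, the variable $z_i$ has density $g_{F,j}(z-m(x_i))$ on the circle. Here $g_{F,j}$ is a trigonometric polynomial determined by $d$ bounded complex coefficients. Hence the family of all possible $g_{F,j}$ has a net $\mathcal G_j$ of total variation radius $n^{-2}$ with $\log|\mathcal G_j|\le C_j\log n$.

*Step 2: solve the coarsened problems.* For a probability measure $\nu$ on $\operatorname{conv}\mathcal M$ and $\lambda>0$, define the loss
$$\Phi_\lambda(\nu,m)=-\lambda\log\int e^{-\|a-m\|^2/\lambda}\,\nu(da).$$
It is small when $\nu$ puts enough mass near $m$. Let $\mathcal M_k^0\subset\mathcal M_k$ be a finite $n^{-2}$-net. For $g\in\mathcal G_j$ and positive integers $k,l$, consider
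$$V_{k,l}(g)=\inf_{\nu(\cdot)}\ \max_{m\in\mathcal M_k^0}E_{m,g}\,\Phi_{l/n}(\nu,m). \tag{2.2}$$
The infimum is over possibly randomized rules that map the coarsened sample $(x_i,z_i)_{i\le N}$ to a measure on $\operatorname{conv}\mathcal M_k^0$. The expectation assumes the coarsened error density $g$. Choose a rule that attains (2.2) to within $1/n$, and let $\nu_{j,g,k,l}$ be its output on the observed coarsened sample. Set
$$\nu=\sum_{j,g,k,l}\frac{2^{-L-d-l}}{k(k+1)|\mathcal G_j|}\,\nu_{j,g,k,l}. \tag{2.3}$$

*Step 3: choose a candidate.* Arrange the remaining observations in $2q$ pairs. For a pair $(x,y),(x',y')$, write $e(a)=y-y'-a(x)+a(x')$. Let
$$t=\frac{\sqrt\delta}{4B},\qquad \rho(u)=1-\frac{\sin(tu)}{tu}.$$
Let $\hat c$ be the average of $\rho''(e(m_0))$ over the first $q$ pairs, and put $\eta=\delta\max(\hat c,0)/64$. The estimator $\hat m$ is a draw from the probability measure proportional to
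$$\exp\Big\{-\eta\sum_{i=q+1}^{2q}\rho(e_i(a))\Big\}\,\nu(da). \tag{2.4}$$

No step uses $F$.

**THEOREM 2.1 (The ideal oracle is attainable).** *Assume* (1), *and let the errors have a density $f$ satisfying* (2) *or* (3). *For all $n\ge2$ and $k\ge1$,*
$$\sup_{m\in\mathcal M_k}E\|\hat m-m\|^2\le(1+\delta)\,R_{(1-\delta)n}(\mathcal M_k,f)+\frac{C\log k}{n}+r_n. \tag{2.5}$$
*The constant $C$ and the sequence $r_n$ depend only on $f$, $B$ and $\delta$. Moreover:*

(a) *under* (2), $r_n\to0$;

(b) *under* (3), $r_n\le C\log n/n$.

*The same conclusions hold for errors with an arbitrary distribution $F$, provided $f$ is the convolution of $F$ with some probability distribution. The constants may then also depend on $F$.*

The design and the classes may change arbitrarily with $n$. For regular errors, the remainder is negligible once the effective dimension $nR_{(1-\delta)n}$ is much larger than $\log(nk)$. For the rough errors in part (a), it is negligible whenever the oracle's risk is bounded away from zero and $\log k=o(n)$. Part (a) cannot be improved.

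**PROPOSITION 2.1.** *Let $\gamma_n\to0$. There are problems $(P_n,\mathcal M_n)$ satisfying* (1) *with $B=1$ that have the following property. For every sequence of estimators $\tilde m_n$, some density $f\le2$ on $[0,1]$ satisfies*
$$\sup_{m\in\mathcal M_n}E\|\tilde m_n-m\|^2\ge\gamma_n\qquad\text{and}\qquad R_{n/2}(\mathcal M_n,f)\le n^{-2}$$
*for infinitely many $n$.*

## 3. Asymptotic relative efficiency.

The oracle's risk generally depends on the whole error density. It depends only on the Fisher information if a sequence of problems $(P_n,\mathcal M_n)$ satisfies (1), with $B$ fixed, and also the following condition.

(4) For every fixed $r>0$, the class $\mathcal M_n$ has an $r$-net of size $e^{o(n)}$. For every $b>0$ there is $r>0$, independent of $n$, such that $E\Delta^4\le b^2E\Delta^2$ for all differences $\Delta$ of members of $\operatorname{conv}\mathcal M_n$ with $\|\Delta\|\le r$.

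**THEOREM 3.1 (Reduction to normal errors).** *Assume* (1) *and* (4). *Let $f$ and $f_*$ be regular densities with the same Fisher information, and fix $\delta\in(0,1/2)$. There is $c>0$ such that, for large $n$,*
$$R_n(\mathcal M_n,f)\le(1+\delta)R_{(1-\delta)n}(\mathcal M_n,f_*)+e^{-cn}.$$

Either density may be normal, so the comparison goes both ways. Combining the two theorems gives a guarantee that assumes nothing about the errors.

**COROLLARY 3.1 (The universal bound).** *Assume* (1), *and suppose that the subclass $\mathcal M_k$, with $k=k(n)$, satisfies* (4). *Let $F$ be any distribution and let $\sigma^2>1/\mathcal I(F)$, where $1/\infty=0$. Equality is allowed if $F$ has a regular density. For large $n$,*
$$\sup_{m\in\mathcal M_k}E\|\hat m-m\|^2\le(1+2\delta)\,R_{(1-2\delta)n}\big(\mathcal M_k,N(0,\sigma^2)\big)+\frac{C\log(nk)}n .$$
*In particular, $\sigma^2$ may be the error variance whenever that is positive and finite.*

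Thus, up to $\delta$ and the remainder, $\hat m$ is never worse than the best procedure under normal errors of the same variance. When the normal minimax risk is asymptotically proportional to the variance, the relative efficiency is at least $\operatorname{Var}(\varepsilon)\mathcal I(F)\ge1$ as $\delta\to0$. Table 1 compares this quantity with the limiting CQR efficiencies of Zou and Yuan (2008). For Cauchy errors, the effective variance falls from $\pi^2/3$ for CQR to $2$.

TABLE 1. *Efficiency relative to least squares*

| | Normal | Double exponential | Logistic | Student, 3 d.f. |
|---|---|---|---|---|
| CQR | 0.955 | 1.5 | 1.097 | 1.9 |
| $\operatorname{Var}(\varepsilon)\mathcal I(F)$ | 1 | 2 | 1.097 | 2 |

## 4. Oracle model selection.

Let $m(x)=x^T\beta$ with $\beta\in\mathbb R^p$, $Ex=0$ and $\Sigma=Exx^T$ positive definite. Assume that, for fixed $\kappa$ and $b_0$,
$$E(x^Tv)^4\le\kappa(v^T\Sigma v)^2\ \text{ for all }v,\qquad \beta^T\Sigma\beta\le b_0^2. \tag{4.1}$$
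Then (1) holds with $B^2=\max(1,4\kappa b_0^2)$, and so does the second part of (4).

Let $\mathcal M_{s,a}$ consist of the vectors satisfying (4.1) with at most $s$ nonzero coefficients, each of absolute value at least $a$. Take as subclasses the full model and all $\mathcal M_{s,a}$ with $s\le n$ and $a\in\{0,1/n,\dots,1\}$. The estimator is linear, $\hat m(x)=x^T\hat\beta$. Since there are $O(n^2)$ subclasses, Theorem 2.1 immediately gives the following.

**COROLLARY 4.1 (Oracle properties).** *For every regular error density, simultaneously for all these $s$ and $a$,*
$$\sup_{\beta\in\mathcal M_{s,a}}E(\hat\beta-\beta)^T\Sigma(\hat\beta-\beta)\le(1+\delta)R_{(1-\delta)n}(\mathcal M_{s,a},f)+\frac{C\log n}{n}.$$
*The same bound holds for the full model. The constant depends only on $f,\kappa,b_0$ and $\delta$. Under* (2), *the bound holds with a remainder tending to zero.*

There is no restriction on $p$ and no restricted eigenvalue condition. The regimes $p\asymp n$ and $s\log(p/s)\asymp n$ are included.

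Suppose that, with $(1-\delta)n$ observations, some procedure knowing $f$, $s$ and $a$ matches the risk of an oracle who also knows the support. Then $\hat\beta$ matches that risk up to the stated terms, although it knows none of these. If $\Sigma\succeq\lambda_0I$ and $a>0$, the model $\{i:|\hat\beta_i|\ge a/2\}$ makes on average at most $4/(\lambda_0a^2)$ times the risk in selection errors.

Known constants for normal errors transfer through Corollary 3.1. In both examples below, $F$ is any distribution with finite Fisher information.

EXAMPLE 1 (Growing dimension). Suppose $\log n\ll p\ll n$. Under (4.1), Oliveira (2016) shows that the sample second moment matrix dominates $(1-C_\kappa\sqrt{(p+\log n)/n})\Sigma$ with probability at least $1-n^{-2}$. Under normal errors, least squares projected onto the parameter set therefore has risk at most $(1+o(1))\sigma^2p/n$. Hence $\hat\beta$ has risk at most
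$$\Big(\frac{1+2\delta}{1-2\delta}+o(1)\Big)\frac{p}{n\,\mathcal I(F)}.$$

EXAMPLE 2 (Sparse regression). Let $x\sim N(0,I_p)$, $s/p\to0$ and $\log n\ll s\log(p/s)\ll n$. Under normal errors the minimax risk over $s$-sparse vectors is $(2+o(1))\sigma^2s\log(p/s)/n$ [Guo et al. (2024); see also Su and Candès (2016)]. Hence $\hat\beta$ has risk at most
$$\Big(\frac{1+2\delta}{1-2\delta}+o(1)\Big)\frac{2s\log(p/s)}{n\,\mathcal I(F)}.$$

## 5. Proofs.

We use two standard variational facts:
$$\Phi_\lambda(\nu,m)=\min_Q\Big\{\int\|a-m\|^2dQ+\lambda\,\mathrm{KL}(Q\|\nu)\Big\}, \tag{5.1}$$
$$\mathrm{KL}(P_1\|P_2)\ge E_1\varphi-E_2(e^\varphi-1)\quad\text{for bounded }\varphi. \tag{5.2}$$
Note that $0\le\Phi_\lambda\le B^2$, and that $\Phi_\lambda$ is nondecreasing in $\lambda$. We may assume $n\ge16/\delta$, so that $q\ge\delta n/16$. Smaller $n$ are absorbed into the constants.

The first lemma is an exponential weights bound of the type in Zhang (2006) and Catoni (2007). The loss $\rho$ makes it valid for every error distribution.

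**LEMMA 5.1.** *For every $F$ there are an integer $l_0$ and a constant $C$, depending only on $F,B,\delta$, such that*
$$E\big[\|\hat m-m\|^2\mid\nu\big]\le(1+\delta/4)\,\Phi_{l_0/n}(\nu,m)+C/n.$$

PROOF. Let $\omega$ be uniform on $[-t,t]$, so that $\rho(u)=E_\omega(1-\cos\omega u)$. Let $\phi$ be the characteristic function of $F$, and put
$$c=E_\omega\,\omega^2|\phi(\omega)|^2\in(0,1].$$
For a candidate $a$, write $\Delta=m-a$, $D=\Delta(x)-\Delta(x')$ and $\zeta=\varepsilon-\varepsilon'$. Then $e(a)=\zeta+D$. By (1),
$$ED^2=2\|\Delta\|^2,\qquad ED^4\le8B^2\|\Delta\|^2.$$
The excess loss $\ell(a)=\rho(\zeta+D)-\rho(\zeta)$ has mean $E_\omega\{|\phi(\omega)|^2E(1-\cos\omega D)\}$. Since $u^2/2-u^4/24\le1-\cos u\le u^2/2$,
$$(1-\delta/48)\,c\|\Delta\|^2\le E\ell(a)\le c\|\Delta\|^2. \tag{5.3}$$
Also $|\ell(a)|\le2$, and $E\ell(a)^2\le2\|\Delta\|^2$ because $|\rho'|\le1$.

The mean of $\hat c$ is $E_\omega\{\omega^2|\phi(\omega)|^2E\cos\omega D\}$, evaluated at $a=m_0$. It lies in $[15c/16,c]$. By Chebyshev's inequality,
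$$\delta c/128\le\eta\le\delta c/32$$
outside an event of probability $C/n$. On that event the loss is at most $B^2$.

Condition on a value of $\eta$ in this interval. The inequality $e^u\le1+u+u^2$ for $|u|\le1$ gives
$$Ee^{-\eta\ell(a)}\le\exp\{-\eta(1-\delta/12)c\|a-m\|^2\}.$$
Let $\hat Q$ be the measure (2.4). Multiply this bound over the $q$ pairs and integrate over $\nu$. The Gibbs variational formula and Jensen's inequality yield
$$q\eta(1-\delta/12)c\,E\!\int\|a-m\|^2d\hat Q\le E\Big[\eta\sum_i\int\ell_i(a)\,d\hat Q+\mathrm{KL}(\hat Q\|\nu)\Big].$$
The measure $\hat Q$ minimizes the expression in brackets. By (5.3), the right side is therefore at most $q\eta c\int\|a-m\|^2dQ+\mathrm{KL}(Q\|\nu)$ for every fixed $Q$. Divide by $q\eta c$ and apply (5.1), with $l_0=\lceil2048/(\delta c)^2\rceil$. $\square$

We next measure the information in one observation. Give $m$ a finitely supported prior on $\mathcal M$. Let $S$ be any random element such that $(m,S)$ is independent of a new triple $(x,\varepsilon,\xi)$, with $\varepsilon\sim f$. Define
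$$W=m(x)-E[m\mid S](x),\qquad v(S)=EW^2,$$
and the mutual informations
$$I_f(S)=I(m;x,y\mid S),\qquad I_j(S)=I(m;x,z\mid S).$$
Condition (1) gives $v(S)\le B^2$ and $EW^4\le B^2v(S)$.

**LEMMA 5.2.** *The following statements hold for all such priors and all $S$. The constants, and the choices of $j$ and $b$, depend only on $f$, $B$ and $\alpha$.*

(a) *Under* (3), $c_1v(S)\le I_f(S)\le C_1v(S)$ *with $c_1>0$. The constants $c_1,C_1$ do not depend on $\alpha$.*

(b) *Under* (3), *for every $\alpha>0$ there is $j$ such that $I_j(S)\ge(1-\alpha)I_f(S)$.*

(c) *Under* (2), *for every $\alpha>0$ there is $j$ such that $I_j(S)\ge I_f(S)-\alpha$.*

(d) *Under* (3), *for every $\alpha>0$ there is $b>0$ such that $EW^4\le b^2v(S)$ implies*
$$\big|I_f(S)-\tfrac12\mathcal I(f)v(S)\big|\le\tfrac\alpha2\,\mathcal I(f)v(S).$$

PROOF. Conditional on $(S,x)$, the variable $W$ has mean zero. The two informations are the averages of the conditional quantities $I(W;Y)$ and $I(W;Z)$, where
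$$Y=W+\varepsilon,\qquad Z=(Y+\xi)\bmod L.$$
We argue conditionally and then average.

(a) We have
$$I(W;Y)=EK(W)-\mathrm{KL}(P_Y\|f). \tag{5.4}$$
This gives the upper bound, since $K(u)\le C_1u^2$.

Let $d(u)=\|\sqrt{f(\cdot-u)}-\sqrt f\|_2$. This function is subadditive, and it is bounded away from zero on $|u|\ge1$. Thus $d(u)^2\ge c\min(u^2,1)$. Relative entropy dominates squared Hellinger distance. For an independent copy $W'$, the triangle inequality therefore gives
$$I(W;Y)\ge\tfrac14E\,d(W-W')^2.$$
After averaging, $W-W'$ is distributed as $\Delta(x)$, where $\Delta$ is the difference of two independent posterior draws. Their mean squared distance is $2v(S)$. By (1), the event $|\Delta(x)|>2B$ contributes at most a quarter of $\|\Delta\|^2$. Hence $\|\Delta\|^2\le6B^2E\min(\Delta(x)^2,1)$, which proves the lower bound.

(b) Let $g=g_{f,j}$ and $K_j(u)=\mathrm{KL}(g(\cdot-u)\|g)$. Data processing gives $0\le K_j\le K$ and $\mathrm{KL}(P_Z\|g)\le\mathrm{KL}(P_Y\|f)$. Subtracting the analogue of (5.4), we obtain
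$$I_f(S)-I_j(S)\le E\{K(W)-K_j(W)\}. \tag{5.5}$$

Let $j=(L,L^2)$ and $L\to\infty$. Then $\xi\to0$ in probability. Thus $\tilde\varepsilon=(\varepsilon+\xi)\bmod L$, represented in $[-L/2,L/2)$, converges weakly to $\varepsilon$. We claim that, for each fixed $A$,
$$\sup_{0<|u|\le A}\frac{K(u)-K_j(u)}{u^2}\to0. \tag{5.6}$$
Fix $\psi\in C_c^\infty$ and extend it periodically for large $L$. Applying (5.2) with $\varphi=u\psi$ and expanding gives
$$K_j(u)\ge u^2\{E\psi'(\tilde\varepsilon)-\tfrac12E\psi(\tilde\varepsilon)^2\}-C_\psi|u|^3,\qquad|u|\le1.$$
By (2.1), we can choose $\psi$ so that the limit of the expression in braces is arbitrarily close to $\mathcal I(f)/2$. By (3), the ratio in (5.6) is then as small as we wish on some interval $|u|\le u_0$, for all large $L$.

On $u_0\le|u|\le A$, take any sequence $u_L\to u$. Lower semicontinuity of relative entropy under weak convergence gives
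$$\liminf K_j(u_L)\ge K(u)=\lim K(u_L).$$
Compactness proves (5.6).

The event $|W|>A$ contributes at most $C_1B^2v(S)/A^2$ to (5.5). Choosing first $A$ and then $L$ makes (5.5) at most $\alpha c_1v(S)$. Now apply (a).

(c) Let $\bar Y=Y\bmod L$, and let $J$ be the integer nearest to $Y/L$. The pair $(\bar Y,J)$ determines $Y$. Thus $I(W;Y)-I(W;\bar Y)$ is at most the entropy of $J$.

Compare the law of $J$ with the subprobability weights $1-\alpha'$ at zero and $\alpha'/(4i^2)$ at $i\ne0$. For $L\ge2$, the average entropy of $J$ is at most
$$-\log(1-\alpha')+E\big[\{\log(4/\alpha')+2\log(1+|Y|)\}\,1\{|Y|\ge L/2\}\big].$$
We have $\log(1+|Y|)\le\log(1+|\varepsilon|)+|W|$ and $EW^2\le B^2$. The variables $\log(1+|Y|)$ are therefore uniformly integrable over all priors and all $S$. Choose $\alpha'$ and then $L$ to make the bound at most $\alpha/2$.

Write $h$ for differential entropy and $\bar\varepsilon=\varepsilon\bmod L$. By (2), $h(\varepsilon)$ is finite. Reduction modulo $L$ lowers it by at most the finite entropy of the integer nearest to $\varepsilon/L$, so $h(\bar\varepsilon)$ is finite too. Adding independent noise on the circle increases entropy, so
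$$I(W;\bar Y)-I(W;Z)\le h(\bar\varepsilon+\xi)-h(\bar\varepsilon).$$
For fixed $L$, the right side tends to zero as $d\to\infty$, by upper semicontinuity of entropy on the circle. Choose $d$ to make it at most $\alpha/2$.

(d) By (3),
$$K(u)\le\tfrac12(1+\alpha/2)\mathcal I(f)u^2+C|u|^3.$$
For a lower bound, let $U$ be $W$ clipped to $[-1,1]$, and fix $\psi\in C_c^\infty$. Apply (5.2) to the joint law of $(W,Y)$ and the product of its marginals, with $\varphi=U\psi(Y)$. Taylor expansion gives
$$E_{\rm joint}\,\varphi=EU\,E\psi(\varepsilon)+EW^2\,E\psi'(\varepsilon)+O(E|W|^3),$$
$$E_{\rm product}(e^\varphi-1)\le EU\,E\psi(\varepsilon)+\tfrac12EW^2\,E\psi(\varepsilon)^2+O(E|W|^3).$$
Here we used $EW=0$ and $E|W|\,EW^2\le E|W|^3$, and the implied constants depend only on $\psi$. By (2.1), a suitable $\psi$ gives
$$I(W;Y)\ge\tfrac12(1-\alpha/2)\mathcal I(f)EW^2-CE|W|^3.$$
After averaging, $E|W|^3\le b\,v(S)$ by the Cauchy–Schwarz inequality. Take $b$ small. $\square$

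To pass from one observation to many, we use the replacement argument behind the "more capable" ordering of channels [Körner and Marton (1977)]. Let $H_A(i)$ be the mutual information between $m$ and $i$ observations of a type $A$, and define $H_{A'}(i)$ similarly. Replace the observations one at a time, taking $S$ to be all the others. The chain rule shows that
$$I_A(S)\ge I_{A'}(S)-\alpha\ \text{ for all }S\quad\Longrightarrow\quad H_A(i)\ge H_{A'}(i)-i\alpha. \tag{5.7}$$
An observation erased independently with probability $\alpha$ carries $1-\alpha$ times its original information. The same argument therefore shows that
$$I_A(S)\ge(1-\alpha)I_{A'}(S)\ \text{ for all }S\quad\Longrightarrow\quad H_A(i)\ge EH_{A'}(\operatorname{Bin}(i,1-\alpha)). \tag{5.8}$$

PROOF OF THEOREM 2.1. Fix $k$, take $l_0$ from Lemma 5.1, and write $\lambda=l_0/n$ and $V=V_{k,l_0}$. The index $j$ will be chosen at the end.

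*Reduction to one coarsened problem.* Choose $g\in\mathcal G_j$ within $n^{-2}$ of $g_{F,j}$. The corresponding sample laws differ by at most $1/n$ in total variation, so
$$V(g)\le V(g_{F,j})+B^2/n.$$
For $m\in\mathcal M_k$, choose $m'\in\mathcal M_k^0$ with $\|m-m'\|\le n^{-2}$. Since $\int|g'|\le C_j$, replacing $m$ by $m'$ changes the law of the coarsened sample by at most $C_j/n$. It changes $\Phi_\lambda$ by at most $2B/n^2$. Hence, under the true distribution,
$$E\Phi_\lambda(\nu_{j,g,k,l_0},m)\le V(g_{F,j})+C_j/n.$$
A component of weight $w$ in (2.3) satisfies
$$\Phi_\lambda(\nu,m)\le\Phi_\lambda(\nu_{j,g,k,l_0},m)+\lambda\log(1/w).$$
If $f$ is a convolution of $F$, adding independent noise to the $z_i$ turns the problem for $g_{F,j}$ into that for $g_{f,j}$. Thus $V(g_{F,j})\le V(g_{f,j})$. Lemma 5.1 now gives
$$\sup_{m\in\mathcal M_k}E\|\hat m-m\|^2\le(1+\delta/4)V(g_{f,j})+\frac{C\log k}n+\frac{C_j\log n}{n}, \tag{5.9}$$
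where $C$ does not depend on $j$.

*Reduction to an information loss.* The risk vectors in (2.2) form a bounded convex set in a finite-dimensional space. By the minimax theorem, $V(g_{f,j})$ is the supremum of the Bayes risks over priors on $\mathcal M_k^0$.

Fix such a prior. Let $\mathcal D$ be a sample of size $N$ with error density $f$, and let $\mathcal D_j$ be its coarsening. Write $v_i$ for the Bayes squared error risk with $i$ uncoarsened observations. The sequence $v_i$ is nonincreasing, and $v_i\le R_i(\mathcal M_k,f)$.

Put $\hat a=E[m\mid\mathcal D]$. Use the rule whose output is the conditional law of $\hat a$ given $\mathcal D_j$. In (5.1), take $Q$ to be the conditional law of $\hat a$ given $(\mathcal D_j,m)$. The Bayes risk is then at most
$$v_N+\lambda I(m;\hat a\mid\mathcal D_j)\le v_N+\lambda\{H_f(N)-H_j(N)\}. \tag{5.10}$$
The inequality holds because $\hat a$ is a function of $\mathcal D$ and $\mathcal D_j$ is a randomization of $\mathcal D$.

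*Part* (a). By Lemma 5.2(c) and (5.7), for every $\alpha>0$ some $j$ makes (5.10) at most $R_N(\mathcal M_k,f)+l_0\alpha$. In (5.9), the resulting remainder is at most $2l_0\alpha+C_j\log n/n$. Its infimum over $\alpha$, with the corresponding $j$, tends to zero. It depends on neither $P$ nor $\mathcal M$.

*Part* (b). Let $\alpha=\min\{\delta/4,\ \delta/(4l_0C_1)\}$, and take $j$ from Lemma 5.2(b). By (5.8),
$$H_j(N)\ge EH_f(M),\qquad M\sim\operatorname{Bin}(N,1-\alpha).$$
Put $N_0=\lfloor(1-\delta)n\rfloor$. Then $N_0\le(1-\delta/2)N$, so $P(M<N_0)\le e^{-cn}$.

By Lemma 5.2(a), the increment $H_f(i+1)-H_f(i)$ is at most $C_1v_i$. This is at most $C_1v_{N_0}$ for $i\ge N_0$, and it is always at most $C_1B^2$. Consequently,
$$H_f(N)-H_j(N)\le\alpha NC_1v_{N_0}+NC_1B^2e^{-cn}.$$
Thus (5.10) is at most $(1+\delta/4)R_{N_0}(\mathcal M_k,f)+C/n$. Insert this in (5.9) and use $(1+\delta/4)^2\le1+\delta$. The index $j$ depends only on $F,f,B,\delta$, which completes the proof. $\square$

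PROOF OF PROPOSITION 2.1. We use successively finer random perturbations, in the manner of Ritov and Bickel (1990). Start from $f_0=1_{[0,1]}$, $w_0=1$ and $a_1=1/10$, and put
$$f_l=f_{l-1}(1+a_ls_l).$$
Here $s_l$ takes the values $\pm1$, is constant on cells of length $w_l$, and satisfies $s_l(y+2b_l)=-s_l(y)$. Choose the parameters in the following order, with $\tau_l=a_l^2/100$.

First choose $b_l$ so that $w_{l-1}/(4b_l)$ is an integer and $I(U;U+\varepsilon)\le\tau_l/4$. Here $U$ is uniform on $\{\pm b_l\}$, and $\varepsilon$ has any of the finitely many possible densities $f_{l-1}$. This is possible because translation is continuous in $L^1$.

Next choose $n_l>n_{l-1}$ so large that $\gamma_{n_l}\le b_l^2/8$, $n_l\tau_l\ge4\log2$ and
$$M_l\exp(-\lfloor n_l/2\rfloor a_l^2/16)\le n_l^{-2},\qquad M_l=\lceil e^{n_l\tau_l}\rceil.$$
Finally choose $w_l$ so that $2b_l/w_l$ is an integer at least $4n_l^2$, and put
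$$a_{l+1}=\min\{a_l^2/200,\ 1/(16n_l)\}.$$
For any choice of signs, the $f_l$ are densities. They converge to a density $f\le2$ with $\int|f-f_l|\le2a_{l+1}$.

For $n=n_l$, let $x$ be uniform on $\{\pm1\}^{M_l}$ and let $\mathcal M_n=\{b_lx_i:i\le M_l\}$. For other $n$, let $\mathcal M_n=\{0\}$.

Given the estimators, choose the signs inductively. Under $f_{l-1}$ and a uniform prior, Fano's inequality shows that the member of $\mathcal M_n$ nearest to $\tilde m_n$ is wrong with probability at least $1/2$.

Now draw the free signs of $s_l$ independently. The average of $\prod_if_l(\varepsilon_i)$ equals $\prod_if_{l-1}(\varepsilon_i)$ unless two errors fall in the same cell modulo $2b_l$. Under $f_{l-1}$ that event has probability at most $1/8$. Some choice of $s_l$ therefore leaves an error probability of at least $3/8$. Passing from $f_l$ to $f$ changes it by at most $1/16$. A wrong choice implies squared loss at least $b_l^2/2$, so the maximal risk is at least $b_l^2/8\ge\gamma_n$.

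On the other hand, $\sqrt{f_l}$ and its translate by $2b_l$ are at $L^2$ distance at least $a_l/\sqrt2$. To see this, integrate over the first half of every block of length $4b_l$. Since $\|\sqrt f-\sqrt{f_l}\|_2\le a_l/10$, the corresponding distance for $f$ is at least $a_l/2$. The one-observation laws of two distinct members of $\mathcal M_n$ thus have Hellinger affinity at most $1-a_l^2/16$. Maximum likelihood with known $f$ and $\lfloor n/2\rfloor$ observations errs with probability at most $n^{-2}$, and its loss is at most one. $\square$

PROOF OF THEOREM 3.1. Write $\mathcal I$ for the common Fisher information. Fix a small $\alpha>0$. Choose $b$ so that Lemma 5.2(d) holds for both densities, and take $r$ from (4).

Use $q=\lfloor\delta n/8\rfloor$ pairs of observations to minimize $\sum_i\rho(e_i(a))$ over an $(r/4)$-net of $\mathcal M_n$. By (5.3), Hoeffding's inequality and a union bound, the minimizer is within $r/2$ of $m$ with probability at least $1-e^{-cn}$. Apply a nearly minimax estimator for the selected ball to the remaining $N=n-2q$ observations. Its values may be taken in the closed convex hull of $\mathcal M_n$, so its loss is at most $B^2$. Hence
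$$R_n(\mathcal M_n,f)\le\sup_{\mathcal M'}R_N(\mathcal M',f)+B^2e^{-cn},$$
where $\mathcal M'$ ranges over subsets of $\mathcal M_n$ of diameter at most $r$.

The risk $R_N(\mathcal M',f)$ is the supremum of the Bayes risks over finitely supported priors. For finite $\mathcal M'$ this is the minimax theorem. The general case follows by taking arbitrarily fine nets, since the total variation distance between $f$ and $f(\cdot-u)$ is $O(|u|)$.

Fix such a prior. By (4) and Lemma 5.2(d), both $I_f(S)$ and $I_{f_*}(S)$ lie between $(1-\alpha)\mathcal Iv(S)/2$ and $(1+\alpha)\mathcal Iv(S)/2$. Each is therefore at least $1-2\alpha$ times the other. By (5.8) and the binomial tail bound, for $n/2\le i\le2n$,
$$H_f(i)\ge H_{f_*}(\lfloor(1-3\alpha)i\rfloor)-Cne^{-cn}.$$
The same holds with the densities interchanged.

Put $N_-=\lfloor(1-3\alpha)(N-q)\rfloor$ and $N_+=\lceil N/(1-3\alpha)\rceil$. For small $\alpha$ and large $n$, we have $N_-\ge(1-\delta)n$ and $N_+-N_-\le q+8\alpha n$. Let $v_i$ and $v_i^*$ be the Bayes risks under the two densities. Then
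$$\begin{aligned}
q(1-\alpha)\tfrac{\mathcal I}2v_N&\le H_f(N)-H_f(N-q)\\
&\le H_{f_*}(N_+)-H_{f_*}(N_-)+Cne^{-cn}\\
&\le(q+8\alpha n)(1+\alpha)\tfrac{\mathcal I}2v^*_{N_-}+Cne^{-cn}.
\end{aligned}$$
Finally, $v^*_{N_-}\le R_{(1-\delta)n}(\mathcal M_n,f_*)$ and $n/q\le16/\delta$. Taking $\alpha$ sufficiently small in terms of $\delta$ proves the theorem. $\square$

PROOF OF COROLLARY 3.1. If $F$ has a regular density, let $f$ be that density. Otherwise let $f$ be the convolution of $F$ with a double exponential density of small scale. Its score is bounded, so it is regular. By (2.1), Fisher information is lower semicontinuous under weak convergence. We may therefore choose the scale so that $1/\mathcal I(f)\le\sigma^2$.

Apply Theorem 2.1(b). Then apply Theorem 3.1 at sample size $\lfloor(1-\delta)n\rfloor$, with $\delta/2$ in place of $\delta$ and $f_*=N(0,1/\mathcal I(f))$. The normal minimax risk is nondecreasing in the variance, since noise can be added to the data. This proves the bound.

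The last assertion follows from $\operatorname{Var}(\varepsilon)\mathcal I(F)\ge1$, in which equality holds only for normal distributions. $\square$

## 6. Concluding remarks.

Zou and Yuan (2008) sought an oracle theory that survives ignorance of the error distribution. For squared error risk and regular errors, Theorem 2.1 shows that this ignorance costs no more than an arbitrarily small fraction of the sample and of the risk, plus $O(\log n/n)$. This holds however complex the model is, and whether or not its minimax risk can be computed. Rough errors allow the same conclusion when the risk does not vanish. Proposition 2.1 shows that they need not allow it otherwise.

The result has several limitations. The estimator solves minimax problems that are generally intractable, and, like the oracle, it uses the design distribution. The logarithmic remainder means that the theorem does not replace the classical theory in fixed dimension. We compare risks, and do not treat exact support recovery or confidence intervals. It remains open whether the design distribution can be left unknown in the same generality, and for which models the ideal oracle can be matched in polynomial time.
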